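\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathrm{H}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Forb}{Forb}
\newcommand{\Fraisse}{Fra\"{\i}ss\'e}
\newcommand{\Nesetril}{Ne\v{s}et\v{r}il}
\newcommand{\Rodl}{R\"odl}

\title[Structural Ramsey numbers of optimal tower height]{Fra\"{\i}ss\'e classes with structural Ramsey numbers\\ of optimal tower height}
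\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ramsey theorem for ordered relational structures holds with witnesses whose size is bounded by a power of the corresponding classical Ramsey number. The bound applies to colorings of copies of an arbitrary structure $\bA$, in every class with disjoint $n$-amalgamation for all $n$. It determines the tower height of the structural Ramsey numbers of these classes exactly: for $|A|\ge3$ and at least four colors, the height is $|A|$. In particular, we obtain the double exponential bound for colorings of triangles conjectured by Conlon, Dellamonica, La Fleur, \Rodl, and Schacht. Furthermore, we show that forbidding irreducible substructures costs at most one more exponential, which determines the tower height in the \Nesetril--\Rodl\ theorem to within one. The proofs use neither the partite construction nor the Hales--Jewett theorem.
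\end{abstract}

\maketitle

\section{Introduction}

Structural Ramsey theory has general tools for showing that a class of finite structures satisfies an analogue of Ramsey's theorem (see the survey \cite{HK}). Much less is known about how large the witnesses have to be. For sets without structure, the answer is classical. Let $R_a(b;r)$ be the least $n$ such that every $r$-coloring of the $a$-element subsets of an $n$-element set is constant on the $a$-element subsets of some $b$-element set. Put $t_1(x)=x$ and $t_{i+1}(x)=2^{t_i(x)}$.

\begin{thm}[Erd\H{o}s--Rado \cite{ER}; Erd\H{o}s--Hajnal, see \cite{GRS}]\label{thm.classical}
Fix $a\ge3$ and $r\ge2$. There is a $c$ such that $R_a(b;r)\le t_a(cb)$ for all $b>a$. If $r\ge4$, there is a $c'>0$ such that $R_a(b;r)\ge t_a(c'b)$ for all large $b$.
\end{thm}

Given a \Fraisse\ class $\K$ in a finite relational language, let $\K^<$ be the class of all linearly ordered expansions of its members. We write $\bC\to(\bB)^{\bA}_r$ if every $r$-coloring of the copies of $\bA$ in $\bC$ is constant on the copies of $\bA$ inside some copy of $\bB$. Copies are always induced. The \emph{structural Ramsey number} $R_\K(a,b;r)$ is the least $N$ such that, for all $\bA,\bB\in\K^<$ with $a$ and $b$ vertices, some $\bC\in\K^<$ with at most $N$ vertices satisfies $\bC\to(\bB)^{\bA}_r$.

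\Nesetril\ and \Rodl\ \cite{NR77} and Abramson and Harrington \cite{AH} proved that this number exists when $\K$ is the class of all finite structures. \Nesetril\ and \Rodl\ proved it for every free amalgamation class. The usual proofs rest on the partite construction \cite{NR89} or on the Graham--Rothschild theorem (see \cite{Mas}), and they give enormous bounds. Coulson, Dobrinen, and Patel \cite{CDP} deduced the Ramsey property for a family of binary classes from their big Ramsey degrees, and ended their paper by asking for better bounds on the size of $\bC$. Big Ramsey degrees cannot serve this purpose in general, since Hu \cite{Hu} has found a finitely constrained free amalgamation class in which they are infinite.

Good bounds are known when $\bA$ is a single edge. Induced Ramsey numbers of graphs are exponential \cite{ACDFM}, and \Rodl, Ruci\'nski, and Schacht \cite{RRS} gave a bound of exponential type for Folkman numbers. The work closest to ours is that of Conlon, Dellamonica, La Fleur, \Rodl, and Schacht \cite{CDLRS}, who bounded the induced Ramsey number of a hypergraph by a power of its ordinary Ramsey number. Their container argument uses the fact that the colored objects, being edges, appear independently in a random hypergraph. This fails for triangles in a graph, and they conjectured that the double exponential bound nevertheless holds in that case.

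In this paper, we prove a bound of the same kind for every $\bA$. The amalgamation property in the statement is recalled in Definition \ref{defn.DAP}. It holds for graphs, directed graphs, tournaments, and hypergraphs, and for all of the unrestricted classes of \cite{CDP}.

\begin{thm}\label{thm.main}
Let $\K$ be a \Fraisse\ class with disjoint $n$-amalgamation for all $n$. Let $\bA,\bB\in\K^<$ have $a$ and $b$ vertices, where $1\le a<b$, let $r\ge2$, and put $R=R_a(b;r)$. Then there is a $\bC\in\K^<$ such that $\bC\to(\bB)^{\bA}_r$ and
\[
|C|\le\bigl(QR^{6b}\bigr)^{2^{a+1}}.
\]
\end{thm}

Here $Q$ is a number depending only on $\bB$, defined in (\ref{eq.Q}). It is at most $2^{b2^b}$ in any language, and at most $2^{O(b^k)}$ in a fixed language of maximum arity $k$. The theorem determines the tower height exactly.

\begin{cor}\label{cor.height}
Let $\K$ be as in Theorem \ref{thm.main}, and fix $a\ge3$ and $r\ge2$. Then $R_\K(a,b;r)\le t_a(cb)$, where $c$ depends only on $a$ and $r$. If $r\ge4$, then
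\[
R_\K(a,b;r)=t_a(\Theta(b)).
\]
\end{cor}

The conjecture of \cite{CDLRS} is the special case in which $\bA$ is a triangle.

\begin{cor}\label{cor.triangles}
For each $r$ there is a $c$ with the following property. For every graph $F$ on $b$ vertices, there is a graph on at most $2^{2^{cb}}$ vertices in which every $r$-coloring of the triangles is constant on the triangles of some induced copy of $F$.
\end{cor}

Our second theorem covers all free amalgamation classes.

\begin{thm}\label{thm.free}
Let $\K$ be a free amalgamation class, and let $\bA,\bB\in\K^<$, $r$, $R$, and $Q$ be as in Theorem \ref{thm.main}. Then there is a $\bC\in\K^<$ such that $\bC\to(\bB)^{\bA}_r$, every irreducible substructure of $\bC$ embeds into $\bB$, and
\[
\log_2|C|\le\bigl(QR^{6b}\bigr)^{60b^2(2a)^a}.
\]
Consequently, for fixed $a\ge3$ and $r\ge4$,
\[
t_a(\Omega(b))\le R_\K(a,b;r)\le t_{a+1}(O(b)).
\]
\end{thm}

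We do not know whether the extra exponential in Theorem \ref{thm.free} is necessary.

Ramsey's theorem cannot be applied directly because, for most $\bA$, no large structure has a copy of $\bA$ on each of its $a$-element subsets. We therefore place a copy of $\bB$ on every $b$-element subset of an $R$-element set, and allow these copies to disagree where they overlap. Ramsey's theorem does apply to this object, which we call a \emph{template}. We then show that any coloring of a large random structure can be imitated by a random coloring of the template. The imitation is built one dimension at a time, and the information attached to $j$-element sets is generated from information attached to smaller sets. The latter has a short description, so a union bound shows that it is nearly independent of the random relations on $j$-element sets. Each dimension costs only a squaring.

Several ingredients come from earlier work. Lemma \ref{lem.simulate} is the multiplicative weights form of weak regularity \cite{FK}, as developed in \cite{TTV,JP}. Union bounds over short descriptions underlie the transference results of \cite{CG,BMS,ST}. The entropy argument for Theorem \ref{thm.free} is modeled on proofs of the Aldous--Hoover theorem \cite{Ald} and on \cite{Tao}; a quantitative form of that theorem appears in \cite{DTV}. It is applied to a finite version of the consistent random expansions studied in \cite{AKL,CT,BJM}. The graph in Lemma \ref{lem.host} combines the valuation constructions of \cite{EHKN} and \cite{HO}.

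\section{Amalgamation properties and Ramsey templates}\label{sec.prelim}

\subsection{Labels and amalgamation}

All languages are finite and relational. An \emph{ordered structure} is a finite structure together with a linear order, which embeddings must preserve. The order is not counted as a symbol of the language. \Fraisse\ classes are assumed to have arbitrarily large members, and to contain the empty structure.

The \emph{label} of a nonempty set $\{x_1<\dots<x_j\}$ in an ordered structure is the set of all pairs $(\mathsf S,(i_1,\dots,i_k))$ such that $\mathsf S$ is a $k$-ary relation symbol, $\{i_1,\dots,i_k\}=\{1,\dots,j\}$, and $\mathsf S(x_{i_1},\dots,x_{i_k})$ holds. An ordered structure is specified by choosing the labels of its nonempty subsets, and these choices are independent of each other. An increasing map is an embedding exactly when it preserves labels.

Let $\Lambda_j$ be the set of labels of the $j$-element subsets of $\bB$. Put
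\begin{equation}\label{eq.Q}
q_j=|\Lambda_j|\qquad\text{and}\qquad Q=\prod_{j=1}^b q_j^{\binom bj}.
\end{equation}
Since $q_j\le2^b$, we have $Q\le2^{b2^b}$. In a fixed language of maximum arity $k$, the $q_j$ are bounded and equal $1$ for $j>k$, so $Q\le2^{O(b^k)}$.

The next property is studied in \cite{Kru}. We state it in terms of labels.

\begin{defn}\label{defn.DAP}
A class $\K$ has \emph{disjoint $n$-amalgamation for all $n$} if the following holds. Whenever all proper substructures of a nonempty ordered structure belong to $\K^<$, the label of its whole universe can be changed so that the result belongs to $\K^<$.
\end{defn}

A structure is \emph{irreducible} if any two of its vertices occur together in a tuple of some relation. We use the standard fact that the free amalgamation classes are the classes $\Forb(\mathcal F)$ of all finite structures embedding no member of $\mathcal F$, where $\mathcal F$ is a set of irreducible structures.

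\subsection{Templates}

Fix $\bA$, $\bB$, and $r$ as in Theorem \ref{thm.main}.

\begin{defn}
A \emph{template} is a finite linearly ordered set $V$ together with a nonempty family of \emph{blocks}. Each block is an ordered structure isomorphic to $\bB$ whose universe is a subset of $V$, with the inherited order. Different blocks may carry different relations on their common vertices. A \emph{cell} is a substructure of a block, possibly empty. Two cells are equal if they have the same universe and the same relations.

The template is \emph{Ramsey} if every $r$-coloring of the cells isomorphic to $\bA$ is constant on those of some block.
\end{defn}

A \emph{$j$-cell} is a cell with $j$ vertices. We write $\cC_j$ for the set of cells with at most $j$ vertices, and $\cC_j(\beta)$ for those that are cells of the block $\beta$. If $\sigma$ and $\tau$ are cells of one block, then $\tau\cap\sigma$ is the cell of that block on their common vertices.

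\begin{lem}\label{lem.template}
There is a Ramsey template with $R=R_a(b;r)$ vertices and $\binom Rb$ blocks.
\end{lem}

\begin{proof}
Place one block on each $b$-element subset of $\{1,\dots,R\}$. Each $a$-element set carries at most one cell isomorphic to $\bA$. Give the set the color of that cell if there is one, and an arbitrary color otherwise. The block on a monochromatic $b$-element set is as required.
\end{proof}

\section{Examples}\label{sec.examples}

\begin{prop}\label{prop.examples}
The following \Fraisse\ classes have disjoint $n$-amalgamation for all $n$.
\begin{enumerate}
\item The class of all finite structures in a given language.
\item The unrestricted classes of \cite{CDP}. In such a class, relations hold only of tuples of distinct vertices, and the $j$-ary relations on each $j$-element set must form a member of a given nonempty list, closed under isomorphism.
\item The classes $\Forb(\mathcal F)$, where the members of $\mathcal F$ are irreducible and have at most two vertices.
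\end{enumerate}
\end{prop}

\begin{proof}
In (1) no change is needed. In (2), choose the top label from the appropriate list. In (3), a single vertex can be given any label occurring in the class, and a larger set can be given the empty label.
\end{proof}

Item (2) includes graphs, directed graphs, tournaments, and uniform hypergraphs. Item (3) includes the $p$-partite graphs with named parts. Theorem \ref{thm.free} adds the $K_p$-free graphs, the Henson directed graphs, and the classes with the Substructure Free Amalgamation Property of \cite{CDP} in all arities.

The table compares these results with the bounds for edges, which were proved for unordered structures. The number of colors is fixed.

\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
Class & $\bA$ & Upper bound & Source\\
\hline
Graphs & edge & $2^{O(b)}$ & \cite{ACDFM}\\
$K_{b+1}$-free graphs, $\bB=K_b$ & edge & $2^{b^{O(1)}}$ & \cite{RRS}\\
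$a$-uniform hypergraphs, $a\ge3$ & edge & $t_a(O(b))$ & \cite{CDLRS}\\
\hline
Classes in Proposition \ref{prop.examples} & any, $a\ge3$ & $t_a(O(b))$ & Cor.\ \ref{cor.height}\\
Free amalgamation classes & any, $a\ge3$ & $t_{a+1}(O(b))$ & Thm.\ \ref{thm.free}\\
\hline
\end{tabular}
\end{center}

\section{Polynomial upper bounds from random structures}\label{sec.poly}

Throughout this section, fix a Ramsey template on $V$ with $M$ blocks, and put
\[
\eta=\frac1{4QM2^b},\qquad Z=4\eta^{-2}M4^b=64\,Q^2M^316^b.
\]

Let $X_v$, for $v\in V$, be disjoint sets of size $N$. Order their union so that $X_v$ precedes $X_w$ whenever $v<w$. For a subset or cell $S$, let $X_S=\prod_{v\in S}X_v$; thus $X_\emptyset$ is a single point. We identify the members of $X_S$ with \emph{transversals}, that is, sets meeting each $X_v$ at most once. For $x\in X_S$ and $\tau\subseteq S$, we write $x_\tau$ for the restriction of $x$ to $\tau$. The symbol $\E_x$ denotes a uniform average.

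Define a random ordered structure $\bG$ on $\bigcup_vX_v$ as follows. For $1\le j\le b$, each $j$-element transversal independently receives a uniformly random label from $\Lambda_j$. All other sets receive the empty label.

For a nonempty cell $\sigma$ and $x\in X_\sigma$, let $e_\sigma(x)=1$ if the label of $x$ in $\bG$ equals the label of the universe of $\sigma$, and let $e_\sigma(x)=0$ otherwise. Put $e_\emptyset=1$. Then, for a block $\beta$, a transversal $x\in X_\beta$ is a copy of $\bB$ exactly when $e_\tau(x_\tau)=1$ for all cells $\tau$ of $\beta$.

\begin{thm}\label{thm.random}
Suppose $N\ge(Z\ln(r+1))^{2^a}$. With probability at least $1-Ze^{-Z}$, the following holds. For every $r$-coloring of the $a$-element transversals, there is a transversal copy of $\bB$ in $\bG$ in which all copies of $\bA$ have the same color.
\end{thm}

\subsection{Checkers}

The following notion records what remains of the Ramsey property of the template after the larger cells have been eliminated.

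\begin{defn}
A \emph{$j$-checker} consists of a finite set $\Omega$ and, for each block $\beta$, a function $\Phi_\beta:\Omega^{\cC_j(\beta)}\to[0,1]$, such that
\begin{equation}\label{eq.cover}
\sum_\beta\Phi_\beta\bigl(\omega\!\restriction\!\cC_j(\beta)\bigr)\ge1\qquad\text{for all }\omega\in\Omega^{\cC_j}.
\end{equation}
\end{defn}

We define $j$-checkers $(\Omega_j,\Phi^j)$ for $j=b,b-1,\dots,0$. It is important that they depend neither on $\bG$ nor on any coloring.

Let $\Omega_b=\{1,\dots,r\}$. Let $\Phi^b_\beta(\omega)=1$ if $\omega$ is constant on the cells of $\beta$ isomorphic to $\bA$, and $\Phi^b_\beta(\omega)=0$ otherwise. Then (\ref{eq.cover}) holds because the template is Ramsey.

Suppose $(\Omega_j,\Phi^j)$ has been defined, where $j\ge1$. Adjoin a new symbol $\bot$, and declare $\Phi^j_\beta$ to be zero whenever one of its arguments is $\bot$. Put
\[
D_j=\ln(|\Omega_j|+1),\qquad
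L_j=\begin{cases}\lceil2\eta^{-2}D_j\rceil&\text{if }j\le a,\\0&\text{if }j>a.\end{cases}
\]
For a $j$-cell $\sigma$, let $I_\sigma$ be the set of pairs $(\beta,\tau)$ such that $\sigma$ is a cell of the block $\beta$ and $\tau\in\cC_j(\beta)\setminus\{\sigma\}$. For every such pair, $\tau\cap\sigma$ is a \emph{proper} substructure of $\sigma$.

An \emph{array} for $\sigma$ is a function $u:I_\sigma\to\Omega_j\cup\{\bot\}$. It determines a function $T_u:\Omega_j\to[0,1]$ by
\[
T_u(\omega)=\max_\beta\ \Phi^j_\beta\bigl(\omega,u(\beta,\cdot)\bigr).
\]
Here $\beta$ ranges over the blocks having $\sigma$ as a cell, $\omega$ is put in coordinate $\sigma$, and $u(\beta,\tau)$ is put in coordinate $\tau$. For a probability distribution $g$ on $\Omega_j$, let $T_u(g)$ be the mean of $T_u$ under $g$. Given arrays $u^1,\dots,u^L$, let $\kappa(u^1,\dots,u^L)$ be the distribution on $\Omega_j$ in which $\omega$ has probability proportional to
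\[
\exp\Bigl(-\eta\sum_{l=1}^LT_{u^l}(\omega)\Bigr).
\]

Let $J$ be the set of tuples $(l,\sigma,\beta,\tau)$ such that $1\le l\le L_j$, $\sigma$ is a $j$-cell, and $(\beta,\tau)\in I_\sigma$. Define
\[
\Omega_{j-1}=\Omega_j\times(\Omega_j\cup\{\bot\})^J.
\]
Given $\omega'\in\Omega_{j-1}^{\cC_{j-1}}$, generate a random $\omega\in\Omega_j^{\cC_j}$ as follows.
\begin{enumerate}
\item For $\rho\in\cC_{j-1}$, let $\omega_\rho$ be the first coordinate of $\omega'_\rho$.
\item For each $j$-cell $\sigma$, independently, draw $\omega_\sigma$ from $\kappa(u^1,\dots,u^{L_j})$, where $u^l(\beta,\tau)$ is the $(l,\sigma,\beta,\tau)$-entry of $\omega'_{\tau\cap\sigma}$.
\end{enumerate}
The law of $\omega_\sigma$ depends only on the values of $\omega'$ at proper substructures of $\sigma$. So, for each block $\beta$, the expectation of $\Phi^j_\beta(\omega\!\restriction\!\cC_j(\beta))$ is a function of $\omega'\!\restriction\!\cC_{j-1}(\beta)$. Let $\Phi^{j-1}_\beta$ be this function. Taking expectations in (\ref{eq.cover}) shows that $(\Omega_{j-1},\Phi^{j-1})$ is a $(j-1)$-checker.

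If $j>a$, then $J$ is empty. Hence, for all $j\ge a$, we have $\Omega_j=\{1,\dots,r\}$, and $\Phi^j_\beta$ is the same indicator function as $\Phi^b_\beta$. In particular, it ignores the cells with more than $a$ vertices.

We now bound the size of the checkers. Since $D_j\ge1$, we have
\begin{equation}\label{eq.L}
(L_j+1)M4^b\le ZD_j.
\end{equation}
As $|J|\le L_jM4^b$, it follows that $D_{j-1}\le(1+|J|)D_j\le ZD_j^2$, that is, $ZD_{j-1}\le(ZD_j)^2$. Also $D_j=\ln(r+1)$ for $j\ge a$. Therefore, for $N$ as in Theorem \ref{thm.random},
\begin{equation}\label{eq.D}
(ZD_j)^2\le(Z\ln(r+1))^{2^a}\le N\qquad(1\le j\le b).
\end{equation}

\subsection{Tests}

A \emph{test} for a $j$-cell $\sigma$, where $j\ge1$, is a family $u$ of maps
\[
u_{\beta,\tau}:X_{\tau\cap\sigma}\to\Omega_j\cup\{\bot\},\qquad(\beta,\tau)\in I_\sigma.
\]
For $x\in X_\sigma$, let $u(x)$ be the array $(\beta,\tau)\mapsto u_{\beta,\tau}(x_{\tau\cap\sigma})$. Given tests $u^1,\dots,u^L$, we call the function $g(x)=\kappa(u^1(x),\dots,u^L(x))$ on $X_\sigma$ their \emph{kernel}.

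\begin{lem}\label{lem.pseudo}
With probability at least $1-Ze^{-Z}$, the following holds for all $1\le j\le b$ and all $j$-cells $\sigma$. If $g$ is the kernel of $L_j$ tests for $\sigma$, and $u$ is a further test for $\sigma$, then
\begin{equation}\label{eq.pseudo}
\E_x\,e_\sigma(x)\,T_{u(x)}(g(x))\ \ge\ q_j^{-1}\,\E_x\,T_{u(x)}(g(x))-\eta.
\end{equation}
\end{lem}

\begin{proof}
Fix $\sigma$ and the $L_j+1$ tests. Then $T_{u(x)}(g(x))$ is a fixed function of $x$ with values in $[0,1]$. The $N^j$ variables $e_\sigma(x)$ are independent, with mean $q_j^{-1}$. By Hoeffding's inequality, (\ref{eq.pseudo}) fails with probability at most $\exp(-2\eta^2N^j)$.

A test consists of at most $M2^b$ maps, each defined on at most $N^{j-1}$ points. By (\ref{eq.L}) and (\ref{eq.D}), the natural logarithm of the number of choices of the tests is at most
\[
(L_j+1)M2^bD_jN^{j-1}\le ZD_j^2N^{j-1}\le N^j/Z\le\eta^2N^j.
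\]
So the conclusion fails for $\sigma$ with probability at most $\exp(-\eta^2N)$. This is at most $e^{-Z}$, since $N\ge Z^2$ and $\eta^2Z\ge1$. There are at most $M2^b\le Z$ cells.
\end{proof}

For the rest of the proof of Theorem \ref{thm.random}, fix a $\bG$ satisfying the conclusion of Lemma \ref{lem.pseudo}. The next lemma replaces an arbitrary function on the support of $e_\sigma$ by a kernel defined on all of $X_\sigma$.

\begin{lem}\label{lem.simulate}
Let $\sigma$ be a $j$-cell, where $j\ge1$, and let $f:X_\sigma\to\Omega_j$. There are $L_j$ tests for $\sigma$ whose kernel $g$ satisfies
\[
\E_x\,e_\sigma(x)\,T_{u(x)}(f(x))\ \ge\ q_j^{-1}\,\E_x\,T_{u(x)}(g(x))-2\eta
\]
for every test $u$ for $\sigma$.
\end{lem}

\begin{proof}
By (\ref{eq.pseudo}), it is enough to arrange that every test $u$ satisfies
\begin{equation}\label{eq.fool}
\E_x\,e_\sigma(x)\bigl[T_{u(x)}(g(x))-T_{u(x)}(f(x))\bigr]\le\eta.
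\end{equation}
If $j>a$, then each $T_{u(x)}$ is a constant function, and there is nothing to prove.

Suppose $j\le a$. For a kernel $g$, define
\[
\Psi(g)=\E_x\,e_\sigma(x)\,\ln\frac1{g(x)(f(x))}\ \ge\ 0.
\]
Start with the empty list of tests. Its kernel is uniform, so $\Psi\le D_j$. If the current kernel $g$ violates (\ref{eq.fool}) for some $u$, append $u$ to the list. Writing $T$ for $T_{u(x)}$, the new kernel is
\[
g'(x)(\omega)=\frac{g(x)(\omega)\,e^{-\eta T(\omega)}}{\sum_{\omega'}g(x)(\omega')\,e^{-\eta T(\omega')}}.
\]
Since $e^{-y}\le1-y+y^2/2$ for $y\ge0$, the logarithm of the denominator is at most $-\eta T(g(x))+\eta^2/2$. Hence
\[
\Psi(g')-\Psi(g)\le\eta\,\E_x\,e_\sigma(x)\bigl[T_{u(x)}(f(x))-T_{u(x)}(g(x))\bigr]+\frac{\eta^2}2<-\frac{\eta^2}2.
\]
The process therefore stops after at most $L_j$ steps. Pad the list to length $L_j$ with the test whose maps are constantly $\bot$, which does not change the kernel.
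\end{proof}

\subsection{Lowering the dimension}

A \emph{$j$-marking} is a family $f$ of functions $f_\tau:X_\tau\to\Omega_j$, for $\tau\in\cC_j$. Its \emph{value} is
\[
\val_j(f)=\sum_\beta\ \E_{x\in X_\beta}\ \Phi^j_\beta\bigl((f_\tau(x_\tau))_{\tau\in\cC_j(\beta)}\bigr)\prod_{\tau\in\cC_j(\beta)}e_\tau(x_\tau).
\]

\begin{lem}\label{lem.descent}
Let $1\le j\le b$ and $p=\binom bj$. For every $j$-marking $f$, there is a $(j-1)$-marking $f'$ such that
\[
\val_j(f)\ge q_j^{-p}\,\val_{j-1}(f')-2\eta Mp.
\]
\end{lem}

\begin{proof}
For each $j$-cell $\sigma$, apply Lemma \ref{lem.simulate} to $f_\sigma$. This gives tests $u^{\sigma,1},\dots,u^{\sigma,L_j}$, with kernel $g_\sigma$. For $\rho\in\cC_{j-1}$ and $y\in X_\rho$, define $f'_\rho(y)\in\Omega_{j-1}$ as follows. Its first coordinate is $f_\rho(y)$. Its $(l,\sigma,\beta,\tau)$-entry is $u^{\sigma,l}_{\beta,\tau}(y)$ if $\tau\cap\sigma=\rho$, and is $\bot$ otherwise.

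Fix a block $\beta$. By the construction of $\Phi^{j-1}$, for each $x\in X_\beta$ we have
\begin{equation}\label{eq.unfold}
\Phi^{j-1}_\beta\bigl((f'_\rho(x_\rho))_\rho\bigr)=\E\,\Phi^j_\beta(\omega),
\end{equation}
where $\omega_\rho=f_\rho(x_\rho)$ for $\rho\in\cC_{j-1}(\beta)$, and the $\omega_\sigma$ for the $j$-cells $\sigma$ of $\beta$ are independent with laws $g_\sigma(x_\sigma)$.

List the $j$-cells of $\beta$ as $\sigma_1,\dots,\sigma_p$. Choose independent random functions $\tilde f_k:X_{\sigma_k}\to\Omega_j$ such that $\tilde f_k(y)$ has law $g_{\sigma_k}(y)$ for each $y$. For $0\le i\le p$, modify the $\beta$-term of $\val_j(f)$ by replacing $f_{\sigma_k}$ with $\tilde f_k$, and deleting the factor $e_{\sigma_k}$, for each $k\le i$. Let $W_i$ be the expectation of the result. Then $W_0$ is the $\beta$-term of $\val_j(f)$. By (\ref{eq.unfold}), $W_p$ is the $\beta$-term of $\val_{j-1}(f')$.

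We claim that $W_{i-1}\ge q_j^{-1}W_i-2\eta$ for $1\le i\le p$. Put $\sigma=\sigma_i$. Condition on the functions $\tilde f_k$ with $k<i$, and on the coordinates of $x$ outside $\sigma$. For each $\tau\in\cC_j(\beta)\setminus\{\sigma\}$, the argument of $\Phi^j_\beta$ in coordinate $\tau$ is now a function of $x_{\tau\cap\sigma}$. So is the factor $e_\tau$, if it has not been deleted. Let $u_{\beta,\tau}$ be this argument, changed to $\bot$ wherever the factor is present and equals zero. For blocks $\beta'\ne\beta$, let all $u_{\beta',\tau}$ be constantly $\bot$.

This defines a test $u$ for $\sigma$. The conditional values of $W_{i-1}$ and $W_i$ are
\[
\E_{y\in X_\sigma}\,e_\sigma(y)\,T_{u(y)}(f_\sigma(y))\qquad\text{and}\qquad\E_{y\in X_\sigma}\,T_{u(y)}(g_\sigma(y)),
\]
respectively. The claim follows from Lemma \ref{lem.simulate} by averaging.

Thus $W_0\ge q_j^{-p}W_p-2\eta p$. Summing over the blocks gives the lemma.
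\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.random}]
Let $\chi$ be an $r$-coloring of the $a$-element transversals. Define a $b$-marking by $f_\tau=\chi\!\restriction\!X_\tau$ if $\tau$ is an $a$-cell, and $f_\tau=1$ otherwise. Every $0$-marking has value at least $1$, by (\ref{eq.cover}). Applying Lemma \ref{lem.descent} for $j=b,\dots,1$, we obtain
\[
\val_b(f)\ge\frac1Q-2\eta M2^b=\frac1{2Q}>0.
\]
So there are a block $\beta$ and an $x\in X_\beta$ at which $\Phi^b_\beta$ and all the factors $e_\tau$ equal $1$. This $x$ is a copy of $\bB$ in which all copies of $\bA$ have the same color.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Use the template from Lemma \ref{lem.template}, so that $M\le R^b$. We have $R\ge b\ge2$. We also have $\binom Ra>r$, since otherwise all $a$-element sets could be given different colors. Hence
\[
Z\ln(r+1)=64\,Q^2M^316^b\ln(r+1)\le Q^2R^{11b}.
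\]
Take $N=(Q^2R^{11b})^{2^a}$, and fix a $\bG$ satisfying the conclusion of Theorem \ref{thm.random}. It has $RN\le(QR^{6b})^{2^{a+1}}$ vertices.

It remains to move $\bG$ into $\K^<$. Go through the nonempty sets of vertices in order of increasing size. When a set is reached, all its proper subsets carry members of $\K^<$. Keep its label if the set then carries a member of $\K^<$. Otherwise, change its label using Definition \ref{defn.DAP}. Let $\bC\in\K^<$ be the result.

Since $\K$ is hereditary, induction on size shows that no label inside a copy of $\bB$ in $\bG$ is changed. Given a coloring of the copies of $\bA$ in $\bC$, color the remaining $a$-element transversals arbitrarily. The copy of $\bB$ provided by Theorem \ref{thm.random} is then a monochromatic copy in $\bC$.
\end{proof}

\begin{rem}
The proof of Theorem \ref{thm.random} is unchanged if the sets $\Lambda_j$ are enlarged. For graphs, we may therefore take $Q=2^{\binom b2}$, and the uniformly random ordered graph on $RN$ vertices is a witness with probability at least $1-Ze^{-Z}$.
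\end{rem}

\section{Forbidding irreducible substructures}\label{sec.free}

This section shows that any witness can be converted, at the cost of one exponential, into a witness with no unwanted irreducible substructures.

\begin{thm}\label{thm.faithful}
Let $\bA$, $\bB$, and $\bC_0$ be ordered structures with $a$, $b$, and $n$ vertices, where $1\le a<b$, and suppose $\bC_0\to(\bB)^{\bA}_r$. Then there is an ordered structure $\bC$ such that $\bC\to(\bB)^{\bA}_r$, every irreducible substructure of $\bC$ embeds into $\bB$, and
\[
\log_2|C|\le n^{30b^2a^a}.
\]
\end{thm}

We may assume that $\bB$ contains at least two copies of $\bA$, since otherwise $\bC=\bB$ works. Then $\bC_0$ contains more than $r$ copies of $\bA$, so $\ln r\le n$.

In this section, a \emph{block} is the vertex set of a copy of $\bB$ in $\bC_0$, and a \emph{face} is a subset of a block. Let $V$ be the union of the blocks, and let $M\le n^b$ be their number.

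\subsection{Patterns and consistent random homomorphisms}

\begin{defn}
A \emph{pattern} is a finite graph $P$ with a map $\pi:P\to V$ which sends each clique injectively onto a face. Homomorphisms and embeddings of patterns are required to commute with $\pi$, and embeddings are induced.
\end{defn}

\begin{lem}\label{lem.host}
Let $m\ge2^b$. There is a pattern $\Gamma$ with $\log_2|\Gamma|\le(nm)^{3b}$, and there are random homomorphisms $\varphi_P:P\to\Gamma$ for all patterns $P$ with at most $m$ vertices, with the following property. For each embedding $e:P\to P'$ between such patterns, $\varphi_{P'}\circ e$ has the same law as $\varphi_P$.
\end{lem}

\begin{proof}
A \emph{name} is a pair $w=(v,i)$ with $v\in V$ and $1\le i\le m$; put $\pi(w)=v$. A set $S$ of names is \emph{bad} if $\pi$ maps it injectively onto a minimal non-face. Then $2\le|S|\le b+1$. An \emph{instance} is a pair $(S,\theta)$, where $S$ is bad and $\theta$ assigns a bit to each two-element subset of $S$.

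A vertex of $\Gamma$ is a triple $(w,\varepsilon,c)$, lying over $\pi(w)$. Here $w$ is a name, and $\varepsilon$ assigns a bit to every other name. An instance $(S,\theta)$ is \emph{active} for this vertex if $w\in S$ and $\theta(\{w,w'\})=\varepsilon(w')$ for all $w'\in S\setminus\{w\}$. The function $c$ assigns to each active instance $(S,\theta)$ a value in $\{1,\dots,|S|-1\}$. Two vertices $(w,\varepsilon,c)$ and $(w',\varepsilon',c')$ are adjacent if
\begin{enumerate}
\item $\pi(w)\ne\pi(w')$,
\item $\varepsilon(w')=\varepsilon'(w)$, and
\item $c$ and $c'$ differ at every instance active for both.
\end{enumerate}

The map $\pi$ is injective on cliques, by (1). If some clique did not lie over a face, it would contain a clique whose set of names $S$ is bad. By (2), its bits would define an instance $(S,\theta)$ active for all its vertices. By (3), these $|S|$ vertices would have distinct values in $\{1,\dots,|S|-1\}$, which is impossible. So $\Gamma$ is a pattern.

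Put $\nu=nm$. There are at most $\nu$ names, and each belongs to at most $\nu^b2^{b^2}\le\nu^{2b}$ instances. Hence $\log_2|\Gamma|\le2\nu+b\nu^{2b}\le\nu^{3b}$.

Given $P$, we choose $\varphi_P(x)=(w_x,\varepsilon_x,c_x)$, for $x\in P$, in three steps. First, choose distinct names $w_x$ with $\pi(w_x)=\pi(x)$, uniformly at random. Second, choose the functions $\varepsilon_x$ uniformly, subject to the condition that, for distinct $x,y\in P$,
\[
\varepsilon_x(w_y)=\varepsilon_y(w_x)\iff x\text{ and }y\text{ are adjacent}.
\]
The vertices of $P$ for which a given instance $(S,\theta)$ is active now form a clique. They lie over a face contained in $\pi(S)$, so there are at most $|S|-1$ of them. Third, give these vertices distinct values in $\{1,\dots,|S|-1\}$, uniformly at random and independently for different instances. The resulting map is a homomorphism.

Let $P$ be an induced subgraph of $P'$, and restrict the three steps for $P'$ to $P$. In the first and third steps, a uniformly random injection restricts to a uniformly random injection. In the second step, the conditions involve disjoint pairs of bits. A condition with $x\in P$ and $y\notin P$ leaves the bit $\varepsilon_x(w_y)$ uniform and independent of the other bits of vertices of $P$. So the restriction has the law of $\varphi_P$.
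\end{proof}

\subsection{Reference vertices}

We define sets $\emptyset=U_0\subseteq U_1\subseteq\cdots$ disjoint from $V$, a graph on $V\cup\bigcup_tU_t$ with no edges inside $V$, and a map $\pi$ to $V$ extending the identity on $V$.

To obtain $U_{t+1}$ from $U_t$, do the following for every block $\beta$ and every proper subset $\sigma$ of $\beta$. Add a new vertex $v'$, with $\pi(v')=v$, for each $v\in\beta\setminus\sigma$. Join these new vertices to each other and to all vertices of $\sigma$. Join $v'$ to a vertex $u\in U_t$ exactly when $v$ is joined to $u$. No other edges are added. Then $|U_t|\le\gamma t$, where $\gamma=Mb2^b$.

For a face $\sigma$, let $P_t(\sigma)$ be the graph induced on $\sigma\cup U_t$, together with all edges inside $\sigma$. If $\sigma\subseteq\sigma'$ and $t\le t'$, then $P_t(\sigma)$ is an induced subgraph of $P_{t'}(\sigma')$.

\begin{lem}\label{lem.reference}
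Each $P_t(\sigma)$ is a pattern. If $\sigma$ is a proper subset of a block $\beta$, then there is an embedding $P_t(\beta)\to P_{t+1}(\sigma)$ which fixes $\sigma\cup U_t$ pointwise and sends $\beta\setminus\sigma$ into $U_{t+1}$.
\end{lem}

\begin{proof}
The embedding sends each $v\in\beta\setminus\sigma$ to the vertex $v'$ added for $(\beta,\sigma)$ at stage $t+1$.

For the first statement, consider a vertex $u$ added for a pair $(\beta_0,\sigma_0)$ at stage $s+1$. A neighbor of $u$ outside $U_s$ is a vertex of $\sigma_0$, or another vertex added for the same pair at the same stage, or a later vertex lying over $\sigma_0$. In each case, it lies over $\beta_0\setminus\{\pi(u)\}$.

It follows that adjacent vertices have different projections. Moreover, a clique which meets $U_t$ lies over a block, as we see by taking $u$ to be one of its earliest vertices in $U_t$. A clique which does not meet $U_t$ is a face.
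\end{proof}

We now fix the parameters. Put
\[
\ell(s)=\bigl\lceil a^2M^22^b(\gamma s+1)^{a-1}\ln r\bigr\rceil,\qquad s_a=0,\qquad s_{j-1}=s_j+\ell(s_j)\quad(1\le j\le a).
\]
The numbers $y_j=\gamma s_j+b$ satisfy $y_a=b$ and $y_{j-1}\le Fy_j^a$, where
\[
F=3\gamma a^2M^22^bn\le3n^{5b+4}.
\]
Since $Fb\le n^{9b}$, we obtain $y_0\le(Fb)^{a^a}\le n^{9ba^a}$. Let $m=n^{9ba^a}$, and take $\Gamma$ from Lemma \ref{lem.host}. Then
\begin{equation}\label{eq.Gamma}
\log_2|\Gamma|\le n^{30b^2a^a},
\end{equation}
and the patterns $P_t(\sigma)$ with $t\le s_0$ have at most $m$ vertices.

\subsection{Gluing random colorings}

Fix an $r$-coloring $\chi$ of the $a$-cliques of $\Gamma$. For each pattern $P$ with at most $m$ vertices, $\chi\circ\varphi_P$ is a random coloring of the $a$-cliques of $P$. By Lemma \ref{lem.host}, the laws of these colorings are preserved by pulling back along embeddings.

For a face $\tau$ and $t\le s_0$, let $Y_t(\tau)$ be the random coloring of those $a$-cliques of $P_t(\tau)$ which contain $\tau$. The variables $Y_t(\tau)$ with $\tau$ inside a single face $\sigma$ have a well-defined joint law, which may be computed in $P_{s_0}(\beta)$ for any block $\beta\supseteq\sigma$. A priori, they have no joint law as $\tau$ ranges over all faces. We shall construct an approximation to one.

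\begin{defn}
A \emph{$(j,t)$-gluing} is a jointly distributed family $(Y'(\tau))$, indexed by all faces with $|\tau|\le j$, in which $Y'(\tau)$ is an $r$-coloring of the same set of cliques as $Y_t(\tau)$. Its \emph{error} is the sum, over all blocks $\beta$, of the total variation distance between the laws of
\[
(Y'(\tau))_{\tau\subseteq\beta,\,|\tau|\le j}\qquad\text{and}\qquad(Y_t(\tau))_{\tau\subseteq\beta,\,|\tau|\le j}.
\]
\end{defn}

Below, $\Ent$ is Shannon entropy with natural logarithms. We use the chain rule, the fact that conditioning does not increase entropy, and Pinsker's inequality, which says that laws with relative entropy $\delta$ are at total variation distance at most $\sqrt{\delta/2}$.

\begin{lem}\label{lem.glue}
Let $1\le j\le a$ and $s\le s_j$. There is a $t$ with $s\le t\le s_{j-1}$ for which the following holds. If there is a $(j-1,t)$-gluing with error $\epsilon$, then there is a $(j,s)$-gluing with error at most $\epsilon+1/(a\sqrt2)$.
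\end{lem}

\begin{proof}
For a face $\sigma$ of size $j$, and for $s\le t\le s+\ell(s)$, put
\[
\xi_\sigma=Y_s(\sigma),\qquad\zeta_t(\sigma)=(Y_t(\tau))_{\tau\subsetneq\sigma},\qquad h_\sigma(t)=\Ent(\xi_\sigma\mid\zeta_t(\sigma)).
\]
Thus $\zeta_t(\sigma)$ records the colors of all $a$-cliques of $P_t(\sigma)$ which do not contain $\sigma$. The function $h_\sigma$ is nonnegative and nonincreasing, and $h_\sigma(s)\le(\gamma s+1)^{a-1}\ln r$. By the choice of $\ell(s)$, there is a $t$ with $s\le t<s+\ell(s)$ such that
\begin{equation}\label{eq.stable}
\sum_\beta\delta_\beta\le\frac1{a^2M},\qquad\text{where }\ \delta_\beta=\sum_{\sigma\subseteq\beta,\,|\sigma|=j}\bigl(h_\sigma(t)-h_\sigma(t+1)\bigr).
\end{equation}
Let $\kappa_\sigma$ be the conditional law of $\xi_\sigma$ given $\zeta_t(\sigma)$, defined arbitrarily on values of probability zero. It does not depend on a choice of block containing $\sigma$.

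Fix a block $\beta$, and list its $j$-element subsets as $\sigma_1,\dots,\sigma_p$. Put $\zeta=(Y_t(\tau))_{\tau\subseteq\beta,\,|\tau|<j}$. The variables $\zeta,\xi_{\sigma_1},\dots,\xi_{\sigma_{i-1}}$ involve only cliques of $P_t(\beta)$ which do not contain $\sigma_i$. The embedding $P_t(\beta)\to P_{t+1}(\sigma_i)$ from Lemma \ref{lem.reference} sends these to cliques which do not contain $\sigma_i$, and it fixes the cliques involved in $\xi_{\sigma_i}$. Hence these variables, jointly with $\xi_{\sigma_i}$, are distributed like a function of $\zeta_{t+1}(\sigma_i)$ jointly with $\xi_{\sigma_i}$. Therefore
\begin{equation}\label{eq.key}
\Ent(\xi_{\sigma_i}\mid\zeta,\xi_{\sigma_1},\dots,\xi_{\sigma_{i-1}})\ge h_{\sigma_i}(t+1).
\end{equation}

Let $\mu$ be the law of $(\zeta,\xi_{\sigma_1},\dots,\xi_{\sigma_p})$. Let $\mu'$ be the law obtained by sampling $\zeta$, and then sampling the $\xi_{\sigma_i}$ independently from the $\kappa_{\sigma_i}$. By the chain rule and (\ref{eq.key}), the relative entropy of $\mu$ with respect to $\mu'$ is
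\[
\sum_{i=1}^p\Bigl(h_{\sigma_i}(t)-\Ent(\xi_{\sigma_i}\mid\zeta,\xi_{\sigma_1},\dots,\xi_{\sigma_{i-1}})\Bigr)\le\delta_\beta.
\]
So $\mu$ and $\mu'$ are at distance at most $\sqrt{\delta_\beta/2}$.

Now take a $(j-1,t)$-gluing $Y'$ with error $\epsilon$. For each face $\sigma$ of size $j$, independently, sample $Y'(\sigma)$ from $\kappa_\sigma$ given $(Y'(\tau))_{\tau\subsetneq\sigma}$. Then restrict each $Y'(\tau)$ with $|\tau|<j$ to the cliques of $P_s(\tau)$. This gives a $(j,s)$-gluing.

Applying the same random operation to two laws does not increase their distance. So the distance on $\beta$ has grown by at most $\sqrt{\delta_\beta/2}$. By the Cauchy--Schwarz inequality and (\ref{eq.stable}), the error has grown by at most $1/(a\sqrt2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.faithful}]
Order the vertices of $\Gamma$ so that $\pi$ is nondecreasing. Give each nonempty clique the label of its projection in $\bC_0$, and give every other set the empty label. Call the resulting structure $\bC$. Its size is bounded by (\ref{eq.Gamma}). Each clique of $\Gamma$ induces a structure isomorphic to a face of $\bC_0$. Each irreducible substructure of $\bC$ is a clique, and so embeds into $\bB$.

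Given an $r$-coloring of the copies of $\bA$ in $\bC$, color the remaining $a$-cliques arbitrarily to obtain $\chi$. Put $k_a=0$. For $j=a,\dots,1$, let $k_{j-1}$ be the number $t$ given by Lemma \ref{lem.glue} for $j$ and $s=k_j$.Sampling $Y_{k_0}(\emptyset)$ gives a $(0,k_0)$-gluing with error zero. Applying Lemma \ref{lem.glue} $a$ times, we obtain an $(a,0)$-gluing with error at most $1/\sqrt2$. Since $U_0=\emptyset$, this gluing is just a random coloring $\psi$ of the $a$-element faces.

Call a block \emph{good} for a coloring if all copies of $\bA$ in it have the same color. Since $\bC_0\to(\bB)^{\bA}_r$, every outcome of $\psi$ has a good block. Therefore
\[
\sum_\beta\Pr\bigl[\beta\text{ is good for }\chi\circ\varphi_{P_0(\beta)}\bigr]\ \ge\ \sum_\beta\Pr\bigl[\beta\text{ is good for }\psi\bigr]-\frac1{\sqrt2}\ >\ 0.
\]
So, for some $\beta$ and some outcome, the clique $\varphi_{P_0(\beta)}(\beta)$ is a copy of $\bB$ in $\bC$ in which all copies of $\bA$ have the same color.
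\end{proof}

\section{Exact tower heights}\label{sec.exact}

We now combine the upper bounds with the classical lower bound.

\begin{lem}\label{lem.lower}
For every \Fraisse\ class $\K$ for which $R_\K(a,b;r)$ exists, we have $R_\K(a,b;r)\ge R_a(b;r)$.
\end{lem}

\begin{proof}
Apply Ramsey's theorem to a large member of $\K^<$, coloring the $a$-element sets by their isomorphism types. This gives a $\bB\in\K^<$ with $b$ vertices, all of whose $a$-element subsets induce the same structure $\bA$. If $|C|<R_a(b;r)$, then some $r$-coloring of the $a$-element subsets of $C$ has no monochromatic $b$-element set. Its restriction to the copies of $\bA$ has no monochromatic copy of $\bB$.
\end{proof}

Fix $a\ge3$ and $r\ge2$. By Theorem \ref{thm.classical} and the bound $Q\le2^{b2^b}$,
\[
60b^2(2a)^a\log_2\bigl(QR^{6b}\bigr)\le60b^2(2a)^a\bigl(b2^b+6b\,t_{a-1}(cb)\bigr).
\]
Since $a-1\ge2$, the right side is at most $t_{a-1}(c''b)$, for a constant $c''$ depending only on $a$ and $r$. Thus
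\begin{equation}\label{eq.tower}
\bigl(QR^{6b}\bigr)^{60b^2(2a)^a}\le t_a(c''b).
\end{equation}

\begin{proof}[Proof of Corollaries \ref{cor.height} and \ref{cor.triangles}]
The upper bound in Corollary \ref{cor.height} follows from Theorem \ref{thm.main} and (\ref{eq.tower}). The lower bound follows from Lemma \ref{lem.lower} and Theorem \ref{thm.classical}. For Corollary \ref{cor.triangles}, order $F$ arbitrarily, and apply the upper bound to the class of graphs, with $\bA$ the ordered triangle. If $b\le3$, the graph $F$ itself suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.free}]
Apply Theorem \ref{thm.main} to the class of all finite structures in the language of $\K$. This gives a witness $\bC_0$ with $n\le(QR^{6b})^{2^{a+1}}$ vertices. Theorem \ref{thm.faithful} then gives a witness $\bC$ with
\[
\log_2|C|\le n^{30b^2a^a}\le\bigl(QR^{6b}\bigr)^{60b^2(2a)^a}.
\]
Write $\K=\Forb(\mathcal F)$, with the members of $\mathcal F$ irreducible. Every irreducible substructure of $\bC$ embeds into $\bB$, so no member of $\mathcal F$ embeds into $\bC$. Hence $\bC\in\K^<$. The last statement follows from (\ref{eq.tower}), Lemma \ref{lem.lower}, and Theorem \ref{thm.classical}.
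\end{proof}

\section{Concluding remarks and open problems}

For free amalgamation classes, our bounds leave a gap of one exponential. The union bound in Lemma \ref{lem.pseudo} needs independent labels, which are not available once cliques are forbidden. The graph in Lemma \ref{lem.host} avoids forbidden cliques, but its size is exponential in that of the patterns.

\begin{question}
Let $\K$ be the class of $K_p$-free graphs, and let $a\ge3$. Is $R_\K(a,b;r)\le t_a(O(b))$?
\end{question}

The problem in \cite{CDP} also concerns classes derived from the rational order. These have transitive relations in their language, and neither of our theorems applies to them.

\begin{problem}
Determine the tower height of the structural Ramsey numbers of finite sets with two independent linear orders, and of finite partial orders with linear extensions.
\end{problem}

Finally, for edges of graphs, the induced Ramsey number is bounded by a power of $R_2(b;2)$ with an absolute exponent \cite{ACDFM}. The exponent in Theorem \ref{thm.main} grows with $b$.

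\begin{question}
For the class of graphs, is there a constant $c$, depending only on $a$ and $r$, such that $R_\K(a,b;r)\le R_a(b;r)^c$ for all $b$?
\end{question}

\end{document}
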